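\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\ft}{\widehat}
\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bv}{\mathbf{v}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Unbounded Sobolev orbits on irrational tori]
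{Unbounded Sobolev orbits for the cubic Schr\"odinger equation on irrational tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing cubic nonlinear Schr\"odinger equation has global
solutions with an unbounded Sobolev norm of order greater than one on a residual
set of four-dimensional rectangular tori. This answers Bourgain's question on the
growth of Sobolev norms for these tori. The proof combines a concentrated
high-frequency cascade with a shadowing argument, in which small oscillations in
the initial data act as a control on the low frequencies.
\end{abstract}

\maketitle

\section{Introduction}\label{SEC:1}

\subsection{Background}
We consider the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}
i\partial_t u+\Delta u=|u|^2u\\
u|_{t=0}=u_0\in H^s(\T^d_\al),
\end{cases}
\qquad \T^d_\al:=\prod_{j=1}^d\R/(2\pi\al_j\Z),
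\end{equation}
where $\al\in(0,\infty)^d$. The Cauchy theory on the standard torus goes back to
Bourgain \cite{Bo93}. On irrational tori, scale-invariant Strichartz estimates
and critical local well-posedness were obtained in certain ranges by Guo-Oh-Wang
\cite{GOW}, building on \cite{Bo07}. The full non-endpoint range of estimates is
due to Bourgain-Demeter \cite{BD} and Killip-Vi\c{s}an \cite{KV}.

When $d=4$, the equation is energy-critical. It is globally well-posed in
$H^1(\T^4_\al)$ for every $\al$ by Yue \cite{Yue}; see also Kwak \cite{Kwak}.
Higher regularity persists by the trilinear estimates behind the local theory
\cite{HTT,KV}. Thus data in $H^s$, $s\ge1$, give solutions in $C(\R;H^s)$.

The conservation of mass and energy bounds the $H^1$-norm for all time. Bourgain
\cite{Bo00} asked whether a higher norm can be unbounded, that is, whether
\begin{equation}\label{unb}
\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty
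\end{equation}
holds for some global solution and some $s>1$. Such a solution exhibits the
transfer of energy to high frequencies expected from the theory of wave
turbulence.

Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT} constructed solutions on
$\T^2$ whose $H^s$-norm grows by an arbitrarily large but finite factor. See
Guardia-Kaloshin \cite{GK} for time estimates and Giuliani-Guardia \cite{GG} for
irrational tori. Hani \cite{Hani} observed that \eqref{unb} would follow, by a
category argument, if such growth could be produced near sufficiently many other
solutions, and he carried this out for modified nonlinearities. For \eqref{NLS}
itself, growth near finite-gap tori is known for $0<s<1$ \cite{GHHMP}. Unbounded
orbits have been found on $\R\times\T^d$, $d\geq 2$, by
Hani-Pausader-Tzvetkov-Visciglia \cite{HPTV}, and for the integrable Szeg\H{o}
equation by G\'erard-Grellier \cite{GeGr}. For upper bounds on irrational tori,
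see \cite{DGG,Deng}. To our knowledge, no global solution of \eqref{NLS}
satisfying \eqref{unb} with $s>1$ was known on any torus.

\subsection{Unbounded orbits on irrational tori}
In the rest of the paper, $d=4$ and $\sigma:=2000$. We identify $\T^4_\al$ with
$\T^4$ by dilating each coordinate, so that the spaces $H^s$ and $C^\infty$ do
not depend on $\al$. A set is \emph{residual} if it contains a dense $G_\delta$
set. The following is our main result.

\begin{theorem}\label{THM:1}
There exists $s_0>1$ with the following property. For each $s\in(1,s_0]$, there is
a residual set of $\al\in(0,\infty)^4$ such that, for every nonempty open set
$O\subset H^s(\T^4_\al)$, at least one of the following holds.
\begin{itemize}
\item[(i)] For a residual set of $u_0\in O$, the solution of \eqref{NLS} satisfies
\[\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty.\]
\item[(ii)] There is a nonempty open subset $O'\subset O$ of $C^\infty(\T^4_\al)$
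such that, for a residual set of $u_0\in O'$, the solution of \eqref{NLS} satisfies
\[\limsup_{t\to\infty}\|u(t)\|_{H^\sigma}=\infty.\]
\end{itemize}
\end{theorem}

Each alternative provides an unbounded orbit above the energy space. Since the
$\al$ with rationally independent entries also form a residual set, we obtain the
following answer to Bourgain's question.

\begin{corollary}\label{COR:1}
On a residual set of irrational tori $\T^4_\al$, there exist $s>1$ and a solution
$u\in C(\R;H^s)$ of \eqref{NLS} satisfying \eqref{unb}. The initial data of such
solutions are dense in the energy space. In particular, they may have arbitrarily
small mass and energy.
\end{corollary}

\begin{remark}\rm
We do not determine which alternative holds, and we obtain no rate of growth. The
tori are generic in the sense of category, and we make no claim about the measure
of this set. The question remains open on the standard torus $\T^4$ and in
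dimensions two and three. The exponents $s_0$ and $\sigma$ are not optimized.
\end{remark}

\subsection{Instability of smooth solutions}
Theorem \ref{THM:1} is deduced from the following statement, in which nothing is
assumed about the solution $u$ except a bound on one Sobolev norm.

\begin{theorem}\label{THM:2}
There exists $s_0>1$ such that the following holds. Let $s\in(1,s_0]$, let
$\mathbf A\subset(0,\infty)^4$ be compact, and let $C_0,\delta,A>0$. Let $K$ be
sufficiently large in terms of these data, and suppose that
\begin{equation}\label{alpha}
\al=(\ell_1,\ell_2,\ell_3,\ell_4)/K\in\mathbf A
\quad\text{with distinct primes }\ell_j.
\end{equation}
Let $u$ be a smooth solution of \eqref{NLS} on $\T^4_\al$ with
\begin{equation}\label{bdd}
\sup_{0\le t\le K^3}\|u(t)\|_{H^\sigma}\le C_0 .
\end{equation}
Then there exist a smooth solution $U$ on $\T^4_\al$ and $T\in[1,K^3]$ such that
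\[
\|U(0)-u(0)\|_{H^s}\le\delta\qquad\text{and}\qquad\|U(T)\|_{H^s}\ge A .
\]
\end{theorem}

The proof has two ingredients. The first is a cascade at a large frequency
$\kappa$. If it involves a bounded number of modes, as in \cite{CKSTT}, and is
small in $H^s$, then it takes a time $\kappa^{2s}$. Over such a time, the
frequency shifts of size $\kappa^{-2}$ caused by $u$ cannot be ignored. We use
instead a wave that refocuses periodically. Since the equation is
energy-critical, this reduces the time to $T\sim K^2\kappa^{2s-2}$, a small power
of $\kappa$. Such waves are governed by the continuous resonant equation of
Faou-Germain-Hani \cite{FGH} and Buckmaster-Germain-Hani-Shatah \cite{BGHS}, into
which we embed the solutions of \cite{CKSTT}.

The cascade acts on $u$ by a force of size $\kappa^{-c}$, which the dynamics near
$u$ may amplify by a factor $e^{CT}$. The second ingredient removes this
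obstruction. We add an artificial damping that holds the low frequencies near
those of $u$. We then reproduce the damping force by nearly resonant triples of
small waves placed in the initial data, and a fixed point argument gives an exact
solution of \eqref{NLS}. Forcing low modes by interactions of high modes is an
idea that appears in Christ's work on non-uniqueness \cite{Christ} and in control
theory \cite{Sar}. Here, the force must be prescribed during the whole interval
$[0,T]$.

The choice \eqref{alpha} makes the two ingredients compatible. The frequency
lattice contains the square lattice $K\Z^4$, which carries the cascade. At the
same time, the resonance function on the full lattice takes values with spacing
$\sim K^{-6}\ll T^{-1}$, which allows the triples to produce general functions of
time.

\medskip

The paper is arranged in the following way. Section \ref{SEC:2} deduces Theorem
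\ref{THM:1} from Theorem \ref{THM:2}. Section \ref{SEC:3} collects the linear
estimates and reduces Theorem \ref{THM:2} to two propositions. The first is
proved in Section \ref{SEC:4}. The second is proved in Section \ref{SEC:6}, after
a study of the continuous resonant equation in Section \ref{SEC:5}. Appendix
\ref{SEC:A} treats a lattice sum.

\section{The category argument}\label{SEC:2}

In this section, we prove Theorem \ref{THM:1} assuming Theorem \ref{THM:2}. We
need a form of continuity with respect to the torus, which follows from the usual
relative energy computation.

\begin{lemma}\label{LEM:stab}
Let $U$ be a smooth solution on $\T^4_{\al_0}$, and suppose that
$\|U(T)\|_{H^s}>n$ for some $T,s\geq 0$. Then $\|U'(T)\|_{H^s}>n$ for every
solution $U'$ on $\T^4_\al$ such that $(\al,U'(0))$ is sufficiently close to
$(\al_0,U(0))$ in $(0,\infty)^4\times H^1$.
\end{lemma}

\begin{proof}
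Work on $\T^4$ with $\Delta_\al=\sum\al_j^{-2}\partial_j^2$, and first let $U'$ be
smooth. Put $z=U'-U$ and $f=(\Delta_\al-\Delta_{\al_0})U$, so that
\[i\partial_tz+\Delta_\al z=|U'|^2U'-|U|^2U-f.\]
Let $\Phi=\frac14|U+z|^4-\frac14|U|^4-\Re(|U|^2U\cj z)$. Then
$\Phi\sim|U|^2|z|^2+|z|^4$ and $|\nabla_U\Phi|\les|U||z|^2+|z|^3$. Define
\[
E=-\tfrac12\jb{\Delta_\al z,z}+\int\Phi-\Re\jb{f,z}+\|z\|_{L^2}^2+\|f\|_{L^2}^2 .
\]
Using the equation and $|z|^3\le|z|^2+|z|^4$, we find
$E'\les_U E+|\al-\al_0|^2$ on $[0,T]$. Hence $z(T)\to0$ in $L^2$ as
$(\al,U'(0))\to(\al_0,U(0))$. The resulting bound extends to $H^1$-data by
well-posedness for fixed $\al$. The lemma follows from the lower semicontinuity
of the $H^s$-norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Let $\mathcal X=(0,\infty)^4\times H^s$ and $\mathcal Y=(0,\infty)^4\times C^\infty$.
Let $\mathcal U_m$ be the interior in $\mathcal X$ of the set where
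$\sup_{t\ge0}\|u(t)\|_{H^s}>m$. Let $\mathcal G_n\subset\mathcal Y$ be the set
where $\sup_{t\ge0}\|u(t)\|_{H^\sigma}>n$, which is open by Lemma
\ref{LEM:stab}. Put
\[\mathcal V=\mathcal X\setminus\bigcap_{m\geq 1}\cj{\mathcal U_m}.\]
Then $\mathcal V$ is open, and each $\mathcal V\cup\mathcal U_m$ is open and dense
in $\mathcal X$.

We claim that $\mathcal G_n$ is dense in $\mathcal V\cap\mathcal Y$. If not, some
$(\al^*,u_0)\in\mathcal V\cap\mathcal Y$ has a neighborhood in $\mathcal Y$ on
which the $H^\sigma$-norm of the solution never exceeds $n$. By the prime number
theorem, there are $\al$ of the form \eqref{alpha} tending to $\al^*$ as
$K\to\infty$. Theorem \ref{THM:2} applies to the solutions with data $u_0$ on
these tori. Together with Lemma \ref{LEM:stab}, it shows that
$(\al^*,u_0)\in\cj{\mathcal U_m}$ for every $m$, a contradiction.

Therefore $\mathcal V\cup\bigcap_m\mathcal U_m$ is residual in $\mathcal X$, and
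$(\mathcal Y\setminus\mathcal V)\cup\bigcap_n\mathcal G_n$ is residual in
$\mathcal Y$. By the Kuratowski-Ulam theorem, the sections of both sets are
residual for a residual set of $\al$. Fix such an $\al$, and let $\mathcal V_\al$
be the section of $\mathcal V$. If $O\cap\mathcal V_\al=\emptyset$, then (i)
holds. Otherwise, (ii) holds with $O'=O\cap\mathcal V_\al\cap C^\infty$.
\end{proof}

\section{Linear estimates and reduction of Theorem \ref{THM:2}}\label{SEC:3}

\subsection{Notations}
From now on, $\al$ is as in \eqref{alpha}, and we work on $\T^4_\al$ with
normalized measure. Its frequency lattice is
\[
\LL=\prod_{j=1}^4\frac K{\ell_j}\Z\supset K\Z^4,
\qquad\text{and we put}\quad\Pi=\ell_1\ell_2\ell_3\ell_4\sim K^4 .
\]
The intrinsic Sobolev norms are equivalent to those fixed in Section \ref{SEC:1},
uniformly for $\al\in\mathbf A$. Implicit constants may depend on
$s,\mathbf A,C_0,\delta,A$, but not on $K$. We write $X\lea Y$ if $X\les K^CY$
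with an \emph{absolute} exponent $C$. Set
\begin{equation}\label{par}
R=K^3,\quad H=K^b,\quad\kappa=H^{10},\quad N=\frac\kappa K,\quad
\gamma=H^{-\frac32},\quad r=\frac{\gamma^3}R,\quad s_0=1+\frac1{40b}.
\end{equation}
The exponents $C$ below do not depend on $b$. We fix $b$ so large that
$K^C\le H^{1/1000}$ for each of them. We also let $\eta=(s-1)/10$.

Let $P$ be the sharp projection onto the frequencies $|\xi|\le R$, and define
\[
\|f\|_{\mu,\Theta}=\|\jb{D/\Theta}^\mu f\|_{L^2},\qquad
\|f\|_{\mathcal W}=\sum_{j=0}^2\kappa^{-j}\|\nabla^jf\|_{L^\infty}.
\]
Multiplying a solution by $e^{2it\|u\|_{L^2}^2}$ changes neither its initial
value nor its norms. We may thus replace the nonlinearity by
\[\NN(u)=(|u|^2-2\|u\|_{L^2}^2)u.\]
We have $\NN(u+e)=\NN(u)+Le+Q_u(e)+\NN(e)$, where
\begin{align*}
Le&=\NN'(u)e=2Ve+u^2\cj e-4\Re\jb{e,u}u,\qquad V=|u|^2-\|u\|_{L^2}^2,\\
Q_u(e)&=2(|e|^2-\|e\|_{L^2}^2)u+e^2\cj u-4\Re\jb{e,u}e .
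\end{align*}
Note that $\ft V(t,0)=0$. By \eqref{bdd}, the functions $u,V,u^2$ and their time
derivatives are bounded in $H^{\sigma-2}$ on $[0,R]$.

\subsection{Linear estimates}
For dyadic $M$, let $\chi_M$ be the piecewise linear function that equals $1$ on
$[-M,M]$ and vanishes outside $[-2M,2M]$. Put
\[k_M(t)=\sup_x\Big|\sum_{n\in\Z}\chi_M(n)e^{i(nx-n^2t)}\Big|.\]
By \cite[Lemma 3.18]{Bo93}, we have
$k_M(2\pi t)\les Mq^{-1/2}(1+M|t-a/q|^{1/2})^{-1}$ whenever $(a,q)=1$, $q\le M$,
and $|t-a/q|\le(qM)^{-1}$. These arcs cover the circle, and integration gives
\begin{equation}\label{weyl}
\int_0^{2\pi}k_M^4\,dt\les M^2\log(2M),\qquad\int_0^{2\pi}k_M^8\,dt\les M^6 .
\end{equation}

\begin{lemma}\label{LEM:Str}
If $I=[t_0,t_1]$ has length at most $1$, then
\[
\|z\|_{L^2_IL^\infty_x}\les\kappa^{1+\eta}
\Big(\|z(t_0)\|_{2,\kappa}+\int_I\|(i\partial_t+\Delta)z\|_{2,\kappa}\,dt\Big).
\]
\end{lemma}

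\begin{proof}
The Schr\"odinger kernel, truncated by $\chi_M$ in each coordinate, is bounded by
$\prod_jk_M(\al_j^{-2}t)$. As in \cite{Bo07,GOW}, H\"older's inequality and
\eqref{weyl} bound its $L^1([-1,1])$-norm by $M^2\log(2M)$. A $TT^*$ argument and a
dyadic sum give $\|e^{it\Delta}f\|_{L^2_IL^\infty_x}\les\|f\|_{H^{1+\eta}}$. Now
use Duhamel's formula.
\end{proof}

Next, we show that damping the low frequencies stabilizes the linearized
equation. Define
\[\DD e=i\partial_te+\Delta e-Le+iRPe .\]

\begin{lemma}\label{LEM:lin}
Let $|\mu|\le1000$, $\Theta\ge R$, and $0\le t\le R$. Then
\[
\|e(t)\|_{\mu,\Theta}\les\|e(0)\|_{\mu,\Theta}+\int_0^t\|\DD e\|_{\mu,\Theta}\,dt'.
\]
\end{lemma}

\begin{proof}
Let $\varpi(\xi)=\jb{\xi/\Theta}^\mu$, $E=\varpi(D)e$, and $f=\varpi(D)\DD e$. In
this proof, $\|\cdot\|$ is the $L^2$-norm. We have
$|\varpi(\xi+k)/\varpi(\xi)-1|\les R^{-1}\jb k^{1001}$ and
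$|\jb{e,u}|\les\|PE\|+R^{-1}\|E\|$. Hence
\[
i\partial_tE+\Delta E=2VE+u^2\cj E-iRPE+F,\qquad
\|F\|\les\|f\|+\|PE\|+R^{-1}\|E\| .
\]
With $h=(1-P)E$, this gives
\[
\frac12\frac d{dt}\|E\|^2=\Im\int u^2\cj h^2-R\|PE\|^2+O\big((\|PE\|+\|F\|)\|E\|\big).
\]
The first term on the right is non-resonant. Indeed, let
\[
B=\sum_{|\xi|,|\xi'|>R}
\frac{\ft{u^2}(\xi+\xi')\,\cj{\ft h(\xi)}\,\cj{\ft h(\xi')}}{|\xi|^2+|\xi'|^2}.
\]
Then $|B|\les R^{-2}\|E\|^2$ and
\[B'=i\int u^2\cj h^2+O\big(R^{-2}(\|E\|+\|F\|)\|E\|\big).\]
Thus $\mathcal E=\frac12\|E\|^2+\Re B$ is comparable to $\|E\|^2$. Since
$C\|PE\|\|E\|\le R\|PE\|^2+C^2R^{-1}\|E\|^2$, we obtain
$\mathcal E'\les R^{-1}\mathcal E+\|f\|\mathcal E^{1/2}$. Gronwall's inequality
completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{THM:2}}
Given $T\in[1,R]$, let $\KK$ be the closed convex set of $y\in C([0,T];PL^2)$
such that
\[
\|y(t)\|_{L^2}\le r,\qquad\|y(t)-y(t')\|_{L^2}\le r\big(|t-t'|+K^{-100}\big).
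\]
For $y\in\KK$, consider the modified equation
\begin{equation}\label{mod}
i\partial_tv+\Delta v=\NN(v)-iR\big(P(v-u)-y\big).
\end{equation}
For smooth data, it has a unique local solution that is smooth in space, and this
solution continues as long as $\int\|v\|_{L^\infty}^2dt$ is finite. We now state
the two main propositions.

\begin{proposition}\label{PROP:control}
Let $T\in[1,R]$. There is a continuous map $y\mapsto Z_y$ from $\KK$ into a
finite-dimensional space of trigonometric polynomials such that the solution $v$
of \eqref{mod} with $v(0)=u(0)+Z_y$ exists on $[0,T]$ and satisfies
\begin{equation}\label{vu}
\|v-u\|_{H^s}+\|v-u\|_{\mathcal W}\lea H^{-1/4}.
\end{equation}
Moreover, $P(v-u)=y_1+y_2$, where
\begin{equation}\label{y12}
\|y_1\|_{L^2}+\|\partial_ty_1\|_{L^2}\le r/2,\qquad\|y_2\|_{L^2}\le rK^{-101}.
\end{equation}
\end{proposition}

\begin{proposition}\label{PROP:cascade}
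There exist $T\in[K^2,R]$ and a smooth function $w_0$ on $[0,T]\times\T^4_\al$
such that
\begin{equation}\label{w0}
\|w_0(0)\|_{H^s}\le\delta/2,\qquad\|w_0(T)\|_{H^s}\ge A+C_0+1,\qquad
\|w_0(t)\|_{2,\kappa}\les\kappa^{-s},
\end{equation}
and the following holds. Let $y\in\KK$, and let $v$ solve \eqref{mod} and satisfy
\eqref{vu} on $[0,T]$. Then the solution $U$ of \eqref{mod} with
$U(0)=v(0)+w_0(0)$ exists on $[0,T]$, and
\begin{equation}\label{Uv}
\|U-v-w_0\|_{2,\kappa}\les\kappa^{-s}T^{-1},\qquad
\int_0^T\|U-v\|_{L^\infty}^2dt\les1 .
\end{equation}
\end{proposition}

Before proving these propositions, we show that they imply Theorem \ref{THM:2}.
Take $T$ from Proposition \ref{PROP:cascade}. For $y\in\KK$, let $v$ and $U$ be
given by the two propositions, and put
\[\Psi(y)=P(U-u).\]
By \eqref{w0} and \eqref{Uv}, we have $\|P(U-v)\|_{L^2}\les H^{-10}\ll rK^{-101}$.
Hence \eqref{y12} shows that $\Psi(\KK)\subset\KK$.

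The solutions $U$ are bounded in $L^\infty_tL^2_x\cap L^2_tL^\infty_x$, uniformly
in $y$. Gronwall's inequality in $L^2$ therefore shows that $\Psi$ is continuous.
By the equation, $\partial_t\Psi(y)$ is bounded in $L^2_t$, uniformly in $y$.
Since $P$ has finite rank, $\Psi(\KK)$ is precompact.

By Schauder's theorem, $\Psi$ has a fixed point $y$. For this $y$, the last term
in \eqref{mod} vanishes for $U$. Thus $U$ is a smooth solution of
$i\partial_tU+\Delta U=\NN(U)$. Finally, \eqref{vu} and \eqref{Uv} give
\[\|U-u-w_0\|_{H^s}\les K^CH^{-1/4}+T^{-1}\]
on $[0,T]$, and the right-hand side tends to $0$ as $K\to\infty$. Theorem
\ref{THM:2} now follows from \eqref{w0} and \eqref{bdd}. \qed

\section{Control of the low frequencies}\label{SEC:4}

In this section, we prove Proposition \ref{PROP:control}. Writing $e=v-u$, we
have
\begin{equation}\label{eeq}
\DD e=iRy+Q_u(e)+\NN(e).
\end{equation}
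We choose the initial data so that the low frequencies of $\NN(e)$ cancel $iRy$.

\subsection{Resonant triples}
Let $T_*=\pi\Pi^2/K^2\sim K^6$. For $|k|\le R$, extend $e^{it|k|^2}\ft y(t,k)$
from $[0,T]$ to a $T_*$-periodic function by linear interpolation on $[T,T_*]$.
The extension is bounded by $r$, and its modulus of continuity is
$\les r(K^6|t-t'|+K^{-100})$. Its Fej\'er mean of order $\sim K^{120}$ thus
approximates it within $O(rK^{-100})$. Summing over $k$, we obtain
\begin{equation}\label{fejer}
-iRy=\sum_{j=1}^Jc_j(y)e^{i(k_j\cdot x-|k_j|^2t+\omega_jt)}+O_{L^2}(rK^{-50})
\end{equation}
on $[0,T]$. Here $J\lea1$, $|k_j|\le R$, $\omega_j\in2K^2\Pi^{-2}\Z$, and
$|\omega_j|\lea1$, all independent of $y$. The coefficients depend continuously
on $y$ and satisfy $|c_j|\le Rr=\gamma^3$.

Let $\vartheta=2^{1/4}$, and consider the orthogonal vectors
\[\bv=(1,\vartheta,\vartheta^2,\vartheta^3),\qquad
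\bv'=(-\vartheta,1,-\vartheta^3,\vartheta^2).\]
Taking the norm in $\mathbb Q(\vartheta)$ gives $|n\cdot\bv|\gtrsim|n|^{-3}$ for
$n\in\Z^4\setminus\{0\}$. The vectors $\bv'$ and $\bv+\bv'$ are images of $\bv$
under invertible integer matrices, so they satisfy the same bound. Since
$\LL\subset(K/\Pi)\Z^4$, it follows that
\begin{equation}\label{dio}
|k\cdot\bv|,\ |k\cdot\bv'|,\ |k\cdot(\bv+\bv')|\gtrsim K^{-12}|k|^{-3},
\qquad k\in\LL\setminus\{0\}.
\end{equation}

\begin{lemma}\label{LEM:triple}
Let $1\le\nu\lea1$ and $\omega\in2K^2\Pi^{-2}\Z$ with $|\omega|\lea1$. Then there
exist $p,q\in\LL$ such that $2p\cdot q=\omega$ and
$|p-\nu H\bv|+|q-\nu H\bv'|\lea H^{4/5}$.
\end{lemma}

\begin{proof}
Write $p=(Kn_i/\ell_i)_{i=1}^4$, and let $n$ range over the cube of side $H^{1/2}$
centered at the point corresponding to $\nu H\bv$. The number of $n$ whose
coordinates have a common prime factor is at most
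\[\sum_{\ell\text{ prime},\ \ell\lea H}(H^{1/2}/\ell+2)^4\le H^2/2.\]
The number of $n$ with $\ell_i\mid n_i$ for some $i$ is $O(H^2/K)$. Choose $n$
outside these sets. Then the four integers $n_i\Pi^2/\ell_i^2$ have no common
factor, so $q\mapsto p\cdot q$ maps $\LL$ onto $K^2\Pi^{-2}\Z$.

The kernel of this map is a lattice of rank three and covolume $\lea H$. By
\eqref{dio}, it has no nonzero vector of length at most $H^{1/10}$. By
Minkowski's second theorem, it contains three independent vectors of length
$\lea H^{4/5}$. Hence every point of the hyperplane $\{2p\cdot q=\omega\}$ lies
within $\lea H^{4/5}$ of a point of $\LL$ in that hyperplane. Since
$\bv\perp\bv'$, the distance from $\nu H\bv'$ to the hyperplane is
$\lea H^{1/2}$.
\end{proof}

Apply the lemma with $\nu=2j-1$ and $\omega=\omega_j$ to obtain $p_j,q_j$. Let
$\Xi$ consist of the $3J$ frequencies
\[k_j+p_j,\qquad k_j+q_j,\qquad k_j+p_j+q_j,\]
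and give them the amplitudes $\beta_\xi=\gamma$, $c_j(y)/(2\gamma^2)$, and
$\gamma$, respectively. Define
\[
Z(t,x)=\sum_{\xi\in\Xi}\beta_\xi e^{i(\xi\cdot x-|\xi|^2t)},\qquad Z_y=Z(0).
\]
Note that $|\beta_\xi|\le\gamma$. Each $\xi\in\Xi$ lies within $H^{9/10}$ of
$\nu H\bv$, $\nu H\bv'$, or $\nu H(\bv+\bv')$, where $\nu$ is odd and positive.
This has the following consequences.

\begin{itemize}
\item[(a)] The points of $\Xi\cup(-\Xi)\cup\{0\}$ are $H/2$-separated.
\item[(b)] For $\xi_i\in\Xi$, we have $|\xi_1-\xi_2+\xi_3|\ge H/2$ unless
$\{\xi_1,\xi_3\}=\{k_j+p_j,k_j+q_j\}$ and $\xi_2=k_j+p_j+q_j$ for some $j$.
\item[(c)] By \eqref{dio}, for $\xi\in\Xi$ and $k\in\LL$ with
$0<|k|\le H^{1/100}$, the number $D_k=2k\cdot\xi+|k|^2$ satisfies
$|D_k|^{-1}\lea|k|^3/H$.
\end{itemize}

Since $|k+p|^2+|k+q|^2-|k+p+q|^2=|k|^2-2p\cdot q$, property (b) shows that
\begin{equation}\label{NZ}
\NN(Z)=\sum_{j=1}^Jc_j(y)e^{i(k_j\cdot x-|k_j|^2t+\omega_jt)}
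+\big(\text{terms of frequency}\ge H/2\big).
\end{equation}

\subsection{A first estimate}
Let $e'=e-Z$. We claim that $v$ exists on $[0,T]$ and
\begin{equation}\label{crude}
\|e'\|_{5,H}\lea\gamma/H=H^{-5/2}.
\end{equation}
This implies \eqref{vu}, since $\|\nabla^je'\|_{L^\infty}\les H^{2+j}\|e'\|_{5,H}$
for $j\le2$.

Let $Z_1$ solve $(i\partial_t+\Delta)Z_1=LZ$ with $Z_1(0)=0$. The term $2VZ$
contributes integrals $2\beta_\xi\int_0^t\ft V(t',k)e^{it'D_k}dt'$ with $k\ne0$.
For $|k|\le H^{1/100}$, we integrate by parts and use (c). For larger $k$, we use
the decay of $\ft V$. The term $u^2\cj Z$ has phases
$|k-\xi|^2+|\xi|^2\gtrsim H^2$, and $|\jb{Z,u}|\lea\gamma H^{-\sigma}$. Therefore
$\|Z_1\|_{5,H}\lea\gamma/H$.

By \eqref{eeq} and $PZ=0$, we have
\[\DD(e'-Z_1)=(L-iRP)Z_1+iRy+Q_u(e)+\NN(e).\]
As long as $\|e'\|_{5,H}\le H^{-9/4}$, we have $\|e'\|_{L^\infty}\les H^{-1/4}$,
and so
\[\|Q_u(e)+\NN(e)\|_{5,H}\lea\gamma^2+H^{-1/4}\|e'\|_{5,H}.\]
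Also $R\|y\|_{L^2}\le\gamma^3$. Lemma \ref{LEM:lin} and a continuity argument now
give \eqref{crude}.

\subsection{The estimate at low frequencies}
We write $\|\cdot\|_-=\|\cdot\|_{-1000,R}$. Multiplication by $u$ or
$\partial_tu$ is bounded in this norm. Moreover, $\|f\|_-\lea\|f\|_{L^1}$ in
general, and $\|f\|_-\lea H^{-10}\|f\|_{L^2}$ if $f$ has only frequencies larger
than $H^{1/100}$. We say that a term is \emph{negligible} if its norm
$\|\cdot\|_-$ is $\lea H^{-5}$. This should be compared with $r=H^{-9/2}K^{-3}$.

By \eqref{crude},
\[\|\NN(e)-\NN(Z)\|_{L^1}\lea\gamma^2\|e'\|_{L^2}
+\|e'\|_{L^\infty}\|e'\|_{L^2}^2\lea H^{-11/2}.\]
Hence \eqref{fejer} and \eqref{NZ} give
\begin{equation}\label{cancel}
\|iRy+\NN(e)\|_-\les rK^{-50}.
\end{equation}

It remains to treat $Q_u(e)$, which requires a cancellation. The term
$\Re\jb{e,u}e$ and the terms quadratic in $e'$ are negligible by \eqref{crude}.
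The terms quadratic in $Z$ are negligible by (a). Up to negligible terms, we are
left with $2Xu+Y\cj u$, where $X$ and $Y$ have frequencies $|k|\le H^{1/100}$,
$\ft X(0)=0$, and
\begin{gather*}
\ft X(k)=\sum_{\xi\in\Xi}\big(\cj{\beta_\xi}\,x_{\xi,k}+\beta_\xi\,\cj{x_{\xi,-k}}\big),
\qquad x_{\xi,k}=e^{it|\xi|^2}\ft e(\xi+k)\quad(k\ne0),\\
\ft Y(k)=2\sum_{\xi\in\Xi}\beta_\xi\,\tilde x_{\xi,k},
\qquad\tilde x_{\xi,k}=e^{-it|\xi|^2}\ft e(k-\xi).
\end{gather*}
By (a), these coefficients of $e$ are coefficients of $e'$. Thus
$|x_{\xi,k}|+|\tilde x_{\xi,k}|\lea H^{-5/2}$. From \eqref{eeq}, (a), and
\eqref{crude}, we obtain
\begin{align*}
i\partial_tx_{\xi,k}&=D_kx_{\xi,k}+2\ft V(k)\beta_\xi+O(K^CH^{-5/2}),\\
i\partial_t\tilde x_{\xi,k}&=(|k-\xi|^2+|\xi|^2)\tilde x_{\xi,k}+O(K^C\gamma).
\end{align*}
We solve these identities for $x_{\xi,k}$ and $\tilde x_{\xi,k}$, and substitute
the results into $\ft X$ and $\ft Y$. Since $V$ is real, the terms containing
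$\ft V$ combine to
\[
-2|\beta_\xi|^2\ft V(k)\Big(\frac1{D_k}+\frac1{D_{-k}}\Big)
=-\frac{4|\beta_\xi|^2\ft V(k)|k|^2}{D_kD_{-k}}=O(K^CH^{-5}).
\]
By (c), each remaining term is either $O(K^C\jb k^3H^{-5})$ or the time
derivative of such a quantity. Consequently,
\[Q_u(e)=\partial_t\Phi+\Phi_1,\]
where $\Phi$, $\Delta\Phi$, and $\Phi_1$ are negligible.

Put $\tilde e=e+i\Phi$. By \eqref{eeq} and \eqref{cancel}, we have
$\|\DD\tilde e\|_-\les rK^{-50}$, and $\tilde e(0)$ is negligible. Lemma
\ref{LEM:lin} gives $\|\tilde e\|_-\les rK^{-47}$ on $[0,T]$. The equation then
gives
\[\|\partial_tP\tilde e\|_{L^2}\les R^2\|\tilde e\|_-+\|\DD\tilde e\|_-\les rK^{-41}.\]
Hence \eqref{y12} holds with $y_1=P\tilde e$ and $y_2=-iP\Phi$. This proves
Proposition \ref{PROP:control}. \qed

\section{Growth for the continuous resonant equation}\label{SEC:5}

In this section, we study the equation $i\partial_tg=\TT(g,g,g)$ on $\R^4$, where
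\[
\TT(g_1,g_2,g_3)(\xi)=\iint g_1(\xi+p)\,\cj{g_2(\xi+p+q)}\,g_3(\xi+q)\,
\delta(p\cdot q)\,dp\,dq .
\]

\begin{proposition}\label{PROP:CR}
Let $s>1$ and $A'>0$. There exist $\tau>0$ and a solution
$g\in C^1([0,\tau];\mathcal S(\R^4))$ such that
\[\big\||\xi|^sg(0)\big\|_{L^2}=1\qquad\text{and}\qquad
\big\||\xi|^sg(\tau)\big\|_{L^2}\ge A'.\]
\end{proposition}

We use the following result on the resonant system on $\Z^2$:
\begin{equation}\label{RS}
i\partial_tB_n=\sum_{\substack{n_1-n_2+n_3=n\\(n_1-n_2)\cdot(n_3-n_2)=0}}
B_{n_1}\cj{B_{n_2}}B_{n_3}.
\end{equation}

\begin{lemma}[{\cite[Section 2]{CKSTT}}]\label{LEM:CKSTT}
Let $s>1$ and $A'>0$. There exist a finite set $S\subset\Z^2\setminus\{0\}$, a
nonzero global solution $B$ of \eqref{RS} supported in $S$, and $\tau>0$ such that
\[\sum_n|n|^{2s}|B_n(\tau)|^2\ge(2A')^2\sum_n|n|^{2s}|B_n(0)|^2 .\]
\end{lemma}

The system in \cite{CKSTT} differs from \eqref{RS} only by complex conjugation
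and a gauge transformation. The lemma combines the construction of the resonant
set with the diffusing orbit of the toy model in that paper.

\begin{proof}[Proof of Proposition \ref{PROP:CR}]
Write $\xi=(\xi',\xi'')\in\R^2\times\R^2$. We place $B$ in the variable $\xi'$,
with a slowly varying envelope in the spirit of the small dispersion analysis of
\cite{CCT}. In the variable $\xi''$, we use a Gaussian, which is a stationary
profile in two dimensions \cite{FGH}.

For $\omega\in\R$, let $\TT_\omega$ be the trilinear operator on $\R^2$ defined
like $\TT$, but with
\[\delta(\omega+p\cdot q)=\frac1{2\pi}\int e^{it(\omega+p\cdot q)}dt\]
in place of $\delta(p\cdot q)$. By duality and the $L^4_{t,x}(\R\times\R^2)$
Strichartz estimate, $\TT_\omega$ is bounded on $L^2(\R^2)$, uniformly in
$\omega$. Since
\[
\TT(g_1,g_2,g_3)(\xi',\cdot)=\iint\TT_{p'\cdot q'}
\big(g_1(\xi'+p',\cdot),g_2(\xi'+p'+q',\cdot),g_3(\xi'+q',\cdot)\big)\,dp'dq',
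\]
the operator $\TT$ is bounded on $\mathbb A=L^1_{\xi'}L^2_{\xi''}$.

The kernel of $\TT$ is positive, derivatives obey the Leibniz rule, and
$\jb\xi\les\jb{\xi+p}+\jb{\xi+q}+\jb{\xi+p+q}$. By induction and Gronwall's
inequality, all norms $\|\jb\xi^m\partial^\beta g\|_{\mathbb A}$ of a solution
stay finite while $\|g\|_{\mathbb A}$ is bounded. Thus Schwartz data remain
Schwartz.

Let $G(\xi'')=e^{-|\xi''|^2/2}$. On $\{p\cdot q=0\}$, the product of the three
Gaussians in $\TT_0(G,G,G)$ equals $G(\xi'')e^{-|\xi''+p+q|^2}$. Also
$\int_{\R^2}\delta(p\cdot(z-p))\,dp=\pi$ for $z\ne0$. Hence
$\TT_0(G,G,G)=\pi^2G$. By the dispersive estimate, $\TT_\omega(G,G,G)$ is the
Fourier transform in $t$ of an $L^2$-valued function with norm $O(\jb t^{-2})$.
It is therefore continuous in $\omega$ and tends to $0$ as $|\omega|\to\infty$.

Take $B$ from Lemma \ref{LEM:CKSTT}. Choose $\phi\in C_c^\infty(\R^2;[0,1])$ equal
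to $1$ on at least half of its support, in measure. For each $x'\in\R^2$,
\[b_n(t,x')=\phi(x')B_n(\phi(x')^2t)\]
solves \eqref{RS}, and
\begin{equation}\label{bn}
\sum_n|n|^{2s}\|b_n(\tau)\|_{L^2}^2\ge2A'^2\sum_n|n|^{2s}\|b_n(0)\|_{L^2}^2 .
\end{equation}
Write $b_n=\int\ft b_n(\zeta)e^{i\zeta\cdot x'}d\zeta$. For small $h>0$, put
$X=h^{-1/2}$ and
\[
g_h(t,\xi)=\frac1{\pi h^2}\sum_{n\in S}\ft b_n\Big(t,\frac{\xi'-Xn}h\Big)G(\xi'').
\]
This function is bounded in $\mathbb A$, uniformly in $h$. For inputs at
$\xi_i'=Xn_i+h\zeta_i$ with $\zeta_i$ fixed, we have
\[p'\cdot q'=X^2(n_1-n_2)\cdot(n_3-n_2)+O(h^{1/2}).\]
As $h\to0$, this tends to $0$ for the triples in \eqref{RS}, and to $\pm\infty$
for all other triples. By dominated convergence,
$i\partial_tg_h-\TT(g_h,g_h,g_h)\to0$ in $L^1([0,\tau];\mathbb A)$. Hence, for
small $h$, the solution $g$ with $g(0)=g_h(0)$ exists on $[0,\tau]$, and
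$\|g(\tau)-g_h(\tau)\|_{\mathbb A}\to0$.

For fixed $\rho>0$, test $g(\tau)$ against the functions
\[
\psi_n=\mathbf 1_{\{|\xi'-Xn|\le\rho h\}}\,
\ft b_n\Big(\tau,\frac{\xi'-Xn}h\Big)G(\xi''),\qquad n\in S.
\]
They have disjoint supports and are bounded in $L^\infty_{\xi'}L^2_{\xi''}$. With
$a_n=\|G\|_{L^2}\|\ft b_n(\tau)\|_{L^2(|\zeta|\le\rho)}$, we have
$\jb{g(\tau),\psi_n}\to a_n^2/\pi$ and $\|\psi_n\|_{L^2}=ha_n$. Applying the
Cauchy-Schwarz inequality and then letting $\rho\to\infty$, we get
\[
\liminf_{h\to0}h^2X^{-2s}\big\||\xi|^sg(\tau)\big\|_{L^2}^2
\ge\pi^{-2}\|G\|_{L^2}^2\sum_n|n|^{2s}\|\ft b_n(\tau)\|_{L^2}^2 .
\]
At $t=0$, the corresponding limit exists and equality holds. By \eqref{bn}, the
weighted norm grows by a factor of at least $A'$ when $h$ is small. The symmetry
$g\mapsto cg(c^2t)$ gives the required normalization.
\end{proof}

\section{The cascade at high frequencies}\label{SEC:6}

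In this section, we prove Proposition \ref{PROP:cascade}. Throughout, we write
$\|\cdot\|=\|\cdot\|_{2,\kappa}$ and use the product estimates
\[
\|fz\|\les\|f\|_{\mathcal W}\|z\|,\qquad
\|zz'\|\les\|z\|_{L^\infty}\|z'\|+\|z'\|_{L^\infty}\|z\| .
\]

\subsection{The approximate solution}
Fix a small $\delta'>0$ and then a large $A'$, and take $g$ and $\tau$ from
Proposition \ref{PROP:CR}. Let $c_*=\zeta(3)/\zeta(4)$, and set
\[
\eps=\delta'\kappa^{-s},\qquad\lambda=\frac\eps{N^2},\qquad
T=\frac\tau{c_*\lambda^2N^6}\sim K^2\kappa^{2s-2}.
\]
By \eqref{par}, $\kappa^{2s-2}\le K^{1/2}$. Hence $K^2\le T\le R$ for large $K$,
and $N^\eta\le K$. Define
\[
w_0(t,x)=\lambda\sum_{n\in\Z^4}g\Big(\frac{\tau t}T,\frac nN\Big)
e^{i(Kn\cdot x-K^2|n|^2t)} .
\]
Then $\|w_0\|\les\eps$. The convergence of Riemann sums gives
$\|w_0(0)\|_{H^s}\sim\delta'$ and $\|w_0(T)\|_{H^s}\gtrsim\delta'A'$ for large
$K$, with constants depending only on $\mathbf A$. We choose $\delta'$ and $A'$ so
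that \eqref{w0} holds.

Let $m(t)=\|w_0(t)\|_{\mathcal W}$. Decompose $g$ smoothly into pieces $g_j$,
$j\ge0$, supported in $|\xi|\les2^j$. The inverse Fourier transform of
$\xi^\beta g_j$ has $L^1$-norm $\les2^{-10j}$. Writing each piece of $w_0$ as a
convolution with the truncated Schr\"odinger kernel, we obtain
\[m(t)\les\lambda\sum_j2^{-10j}k_{M_j}(K^2t)^4,\qquad M_j\sim2^jN.\]
Thus \eqref{weyl} gives, for every interval $I\subset[0,T]$ of length at most $1$,
\begin{equation}\label{m}
\int_Im^2\,dt\les\lambda^2N^6\sim T^{-1},\qquad\int_Im\,dt\les\eps\log N .
\end{equation}

Next, expand
\[
|w_0|^2w_0=\lambda^3\sum_{n\in\Z^4}\sum_{\omega\in\Z}S_\omega(t,n)
e^{i(Kn\cdot x-K^2|n|^2t+2K^2\omega t)},
\]
where
\[
S_\omega(t,n)=\sum_{p\cdot q=\omega}g\Big(\frac{n+p}N\Big)
\cj g\Big(\frac{n+p+q}N\Big)g\Big(\frac{n+q}N\Big)
\]
and $g$ is evaluated at time $\tau t/T$. The summand is a Schwartz function of
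$(n,p,q)/N$. Hence Lemma \ref{LEM:sum} below yields
\begin{align*}
|S_\omega|+T|\partial_tS_\omega|&\les N^{6+\eta/2}\jb{n/N}^{-10}\jb{\omega/N^2}^{-1},\\
S_0&=c_*N^6\,\TT(g,g,g)(n/N)+O\big(N^5\jb{n/N}^{-10}\big).
\end{align*}
We remove the non-resonant terms by the correction
\[
w_1=-\lambda^3\sum_n\sum_{\omega\ne0}\frac{S_\omega(t,n)}{2K^2\omega}
e^{i(Kn\cdot x-K^2|n|^2t+2K^2\omega t)} .
\]
We have $\|w_1\|\les\eps\lambda^2N^{6+\eta}K^{-2}\les\eps/T$. By the choice of
$T$ and the equation for $g$,
\begin{equation}\label{f1}
(i\partial_t+\Delta)(w_0+w_1)=\NN(w_0)+f_1,\qquad
\|f_1\|\les\frac\eps{TN}+\eps^3+\frac\eps{T^2}\les\frac\eps{T^2}.
\end{equation}
The three errors come from $S_0$, from the term $2\|w_0\|_{L^2}^2w_0$, and from
$\partial_tS_\omega$, respectively. In particular,
$\|(i\partial_t+\Delta)w_1\|\les\eps(m^2+T^{-1})$. Lemma \ref{LEM:Str} and
\eqref{m} show that, for $|I|\le1$,
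\begin{equation}\label{w1}
\|w_1\|_{L^2_IL^\infty_x}\les\kappa^{1+\eta}\eps/T .
\end{equation}

\subsection{Interaction with the background}
Let $z_1$ be the solution of
\[(i\partial_t+\Delta)z_1=(L-iRP)(w_0+w_1),\qquad z_1(0)=0.\]

\begin{lemma}\label{LEM:z1}
On $[0,T]$, we have $\|z_1\|\lea\eps N^{-1/3}$. Moreover, $z_1$ satisfies the
bound \eqref{w1}.
\end{lemma}

\begin{proof}
The function $w_0+w_1$ is a superposition of waves
\[
\psi=\sum_na(t,n)e^{i(Kn\cdot x-K^2|n|^2t+\nu t)},\qquad
|a|+|\partial_ta|\le\lambda\jb{n/N}^{-10},
\]
with $\nu\in\R$ and with total weight $O(1)$. It suffices to treat one such wave,
uniformly in $\nu$. The terms $\Re\jb{\psi,u}u$ and $RP\psi$ have norm
$\lea\lambda=\eps N^{-2}$.

In the Duhamel integrals of $V\psi$ and $u^2\cj\psi$, fix the frequency $k$ of
$V$ or $u^2$. The phases are
\[
2Kk\cdot n+|k|^2+\nu\quad(k\ne0)\qquad\text{and}\qquad|k-Kn|^2+K^2|n|^2-\nu .
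\]
As a function of a suitable coordinate of $n$, each phase is either linear with
slope $\gtrsim1$ or quadratic with leading coefficient $2K^2$. On each line in
that direction, it is therefore at most $N^{1/3}$ in absolute value for only
$O(N^{1/3})$ values of $n$.

These $n$ carry a part of $\psi$ of norm $\les\eps(N^{1/3}/N)^{1/2}=\eps N^{-1/3}$.
For the other $n$, an integration by parts in time gains $N^{-1/3}$. The sum over
$k$ converges by the regularity of $u$. This proves the first bound.

For the second bound, note that $\|(i\partial_t+\Delta)z_1\|\lea\eps$. Apply Lemma
\ref{LEM:Str} on subintervals of length $N^{-1/3}$ and sum the squares. This
gives $\|z_1\|_{L^2_IL^\infty_x}\lea\kappa^{1+\eta}\eps N^{-1/6}$, which is
stronger than \eqref{w1}.
\end{proof}

\subsection{The remainder}
Let $W=U-v$. Since $U$ and $v$ solve \eqref{mod} with the same $y$, we have
\[\DD W=\NN(W)+(\NN'(v)-L)W+Q_v(W),\qquad W(0)=w_0(0).\]
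Write $W=w_0+z$ and $z=w_1+z_1+z_2$. Then $z_2(0)=-w_1(0)$, and \eqref{f1} gives
\begin{equation}\label{z2}
\DD z_2=\NN(W)-\NN(w_0)+(\NN'(v)-L)W+Q_v(W)-f_1+(L-iRP)z_1 .
\end{equation}
We argue by continuity. Let $[0,t_1]\subset[0,T]$ be an interval on which $U$
exists and
\begin{equation}\label{boot}
\int_0^{t_1}\big(\|z\|_{L^\infty}+\|z\|_{L^\infty}^2\big)\,dt\le1 .
\end{equation}
By \eqref{vu}, $\|v\|_{\mathcal W}\les1$. The product estimates yield
\begin{align*}
\|\NN(W)-\NN(w_0)\|&\les\big(m^2+\|z\|_{L^\infty}^2\big)\|z\|,\\
\|Q_v(W)\|&\les m\eps+\big(m+\|z\|_{L^\infty}\big)\|z\|,\\
\|(\NN'(v)-L)W\|&\lea H^{-1/4}\big(\eps+\|z\|\big).
\end{align*}
By \eqref{m} and \eqref{boot}, the coefficients of $\|z\|$ have integral $O(1)$
over $[0,t_1]$. By \eqref{m}, \eqref{f1}, and Lemma \ref{LEM:z1}, all other terms
in \eqref{z2} have $L^1_t$-norm $\les\eps/T$. Also
$\|w_1\|+\|z_1\|\les\eps/T$. Lemma \ref{LEM:lin} and Gronwall's inequality
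therefore give
\begin{equation}\label{zbound}
\sup_{[0,t_1]}\big(\|z\|+\|z_2\|\big)+\int_0^{t_1}\|\DD z_2\|\,dt\les\eps/T .
\end{equation}

It remains to improve \eqref{boot}. We have
\[(i\partial_t+\Delta)(1-P)z_2=(1-P)(\DD z_2+Lz_2),\qquad
\|Pz_2\|_{L^\infty}\les R^2\|z_2\|.\]
By Lemma \ref{LEM:Str} and \eqref{zbound}, the function $z_2$ satisfies the bound
\eqref{w1} for $I\subset[0,t_1]$. So do $w_1$ and $z_1$, and hence so does $z$.
Summing over $O(T)$ intervals, we bound the left-hand side of \eqref{boot} by a
constant times
\[\kappa^{1+\eta}\eps=\delta'\kappa^{\eta-(s-1)},\]
which tends to $0$ as $K\to\infty$. Thus $U$ exists on $[0,T]$, and \eqref{boot}
and \eqref{zbound} hold with $t_1=T$. Together with \eqref{m}, they imply
\eqref{Uv}. This completes the proof of Proposition \ref{PROP:cascade}, and hence
of Theorems \ref{THM:2} and \ref{THM:1}. \qed

\appendix

\section{On the lattice sums $S_\omega$}\label{SEC:A}

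Estimates of the following type are known from the circle method; see
\cite{HB,BGHS}. We give a short direct proof of the case used above.

\begin{lemma}\label{LEM:sum}
Let $F\in\mathcal S(\R^4\times\R^4)$, $N\ge1$, $\omega\in\Z$, and $\theta>0$. With
sums over $p,q\in\Z^4$, we have
\begin{align}
\sum_{p\cdot q=\omega}|F(p/N,q/N)|&\les_\theta N^{6+\theta}\jb{\omega/N^2}^{-1},
\label{A1}\\
\sum_{p\cdot q=0}F(p/N,q/N)
&=\frac{\zeta(3)}{\zeta(4)}N^6\iint F(x,y)\,\delta(x\cdot y)\,dx\,dy+O(N^5).
\label{A2}
\end{align}
The constants are bounded by a Schwartz seminorm of $F$.
\end{lemma}

\begin{proof}
For $|p|,|q|\le B$, the equation $p_iq_i=a$ has $O(B^\theta)$ solutions if
$a\ne0$, and $O(B)$ solutions if $a=0$. Separating the cases $p_4q_4\ne0$ and
$p_4q_4=0$, we see that $p\cdot q=\omega$ has $O(B^{6+\theta})$ solutions. It has
none if $|\omega|>B^2$. A dyadic decomposition gives \eqref{A1}.

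We turn to \eqref{A2}. The term $p=0$ contributes $O(N^4)$. Let
$\widetilde F(x,\cdot)$ be the Fourier transform of $F(x,\cdot)$, with kernel
$e^{-2\pi iy\cdot z}$. For $p\ne0$, the Poisson summation formula gives
\[
\sum_{q\perp p}F(p/N,q/N)
=N^4\sum_{n\in\Z^4}\int_0^1\widetilde F\big(p/N,N(n-tp)\big)\,dt .
\]

First, consider the terms with $n\notin\R p$. Up to an error $O(1)$ in the total
sum, we may assume that $|p|\le N^{1+\theta}$ and that $n$ lies within
$N^{\theta-1}$ of the segment $[0,p]$. Then $1\le|n\wedge p|\le N^{2\theta}$ and
$|p|\ge N^{1-\theta}$, and each term is $O(N^{2+\theta})$. There are
$O(N^{12\theta})$ possible values of $n\wedge p$. For a given value, a nonzero
$2\times2$ minor leaves $O(N^{2+3\theta})$ choices for its four entries, by the
divisor bound. These entries and $n\wedge p$ determine $n$ and $p$. For small
$\theta$, the total contribution is $O(N^5)$.

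The terms with $n\in\R p$ sum to $N^2\gcd(p)\,G(p/N)$, where
\[G(x)=\int_\R\widetilde F(x,tx)\,dt=|x|^{-1}\int_{x^\perp}F(x,y)\,dy .\]
We have $|G|+|x||\nabla G|\les|x|^{-1}\jb x^{-10}$. Hence $\sum_{p\ne0}G(hp)$
equals $h^{-4}\int G+O(h^{-3})$ for $h\le1$, and is $O(h^{-10})$ for $h\ge1$.
Writing $\gcd(p)=\sum_{a\mid p}\varphi(a)$ with Euler's function $\varphi$, we
obtain
\[
\sum_{p\ne0}\gcd(p)\,G(p/N)=\sum_{a\ge1}\varphi(a)\sum_{p\ne0}G(ap/N)
=N^4\sum_{a\ge1}\frac{\varphi(a)}{a^4}\int G+O(N^3).
\]
Since $\sum_a\varphi(a)a^{-4}=\zeta(3)/\zeta(4)$, this proves \eqref{A2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo93} J.~Bourgain, \emph{Fourier transform restriction phenomena for
certain lattice subsets and applications to nonlinear evolution equations. I.
Schr\"odinger equations}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{Bo00} J.~Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct.
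Anal. (2000), Special Volume, Part I, 32--56.

\bibitem{Bo07} J.~Bourgain, \emph{On Strichartz's inequalities and the nonlinear
Schr\"odinger equation on irrational tori}, Ann. of Math. Stud. 163 (2007), 1--20.

\bibitem{BD} J.~Bourgain, C.~Demeter, \emph{The proof of the $\ell^2$ decoupling
conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{BGHS} T.~Buckmaster, P.~Germain, Z.~Hani, J.~Shatah, \emph{Effective
dynamics of the nonlinear Schr\"odinger equation on large domains}, Comm. Pure
Appl. Math. 71 (2018), 1407--1460.

\bibitem{Christ} M.~Christ, \emph{Nonuniqueness of weak solutions of the
nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CCT} M.~Christ, J.~Colliander, T.~Tao, \emph{Ill-posedness for nonlinear
Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao,
\emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear
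Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{Deng} Y.~Deng, \emph{On growth of Sobolev norms for energy critical NLS
on irrational tori: small energy case}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{DGG} Y.~Deng, P.~Germain, L.~Guth, \emph{Strichartz estimates for the
Schr\"odinger equation on irrational tori}, J. Funct. Anal. 273 (2017).

\bibitem{FGH} E.~Faou, P.~Germain, Z.~Hani, \emph{The weakly nonlinear large-box
limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 29
(2016), 915--982.

\bibitem{GeGr} P.~G\'erard, S.~Grellier, \emph{The cubic Szeg\H{o} equation and
Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GG} F.~Giuliani, M.~Guardia, \emph{Sobolev norms explosion for the cubic
NLS on irrational tori}, Nonlinear Anal. 220 (2022).

\bibitem{GHHMP} M.~Guardia, Z.~Hani, E.~Haus, A.~Maspero, M.~Procesi,
\emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic
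finite gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. 25 (2023).

\bibitem{GK} M.~Guardia, V.~Kaloshin, \emph{Growth of Sobolev norms in the cubic
defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015),
71--149.

\bibitem{GOW} Z.~Guo, T.~Oh, Y.~Wang, \emph{Strichartz estimates for
Schr\"odinger equations on irrational tori}, Proc. Lond. Math. Soc. 109 (2014),
975--1013.

\bibitem{Hani} Z.~Hani, \emph{Long-time instability and unbounded Sobolev orbits
for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal.
211 (2014), 929--964.

\bibitem{HPTV} Z.~Hani, B.~Pausader, N.~Tzvetkov, N.~Visciglia, \emph{Modified
scattering for the cubic Schr\"odinger equation on product spaces and
applications}, Forum Math. Pi 3 (2015), e4.

\bibitem{HB} D.~R.~Heath-Brown, \emph{A new form of the circle method, and its
application to quadratic forms}, J. Reine Angew. Math. 481 (1996), 149--206.

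\bibitem{HTT} S.~Herr, D.~Tataru, N.~Tzvetkov, \emph{Strichartz estimates for
partially periodic solutions to Schr\"odinger equations in 4d and applications},
J. Reine Angew. Math. 690 (2014), 65--78.

\bibitem{KV} R.~Killip, M.~Vi\c{s}an, \emph{Scale invariant Strichartz estimates
on tori and applications}, Math. Res. Lett. 23 (2016), 445--472.

\bibitem{Kwak} B.~Kwak, \emph{Global well-posedness of the energy-critical
nonlinear Schr\"odinger equations on $\T^d$}, arXiv:2411.18163.

\bibitem{Sar} A.~Sarychev, \emph{Controllability of the cubic Schr\"odinger
equation via a low-dimensional source term}, Math. Control Relat. Fields 2 (2012).

\bibitem{Yue} H.~Yue, \emph{Global well-posedness for the energy-critical
focusing nonlinear Schr\"odinger equation on $\T^4$}, J. Differential Equations
280 (2021), 754--804.

\end{thebibliography}

\end{document}
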